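\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\title{Countably infinite groups are not Cayley bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{question}[theorem]{Question}

\newcommand{\Pa}{\mathcal{P}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\begin{abstract}
We prove that every countably infinite group has a generating set whose Cayley graph has infinite diameter. This answers a question of Bergman. The corresponding statement holds for countably infinite rings and division rings. Countability cannot be weakened to countable cofinality, even for simple locally indicable groups.
\end{abstract}

\maketitle

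\section{Introduction}

The purpose of this paper is to decide whether a countably infinite group can be bounded in all of its word metrics. For a generating set $S$ of a group $G$, let $|g|_S$ be the least length of a word in $S^{\pm 1}$ which represents $g$. The group is \emph{Cayley bounded} if $|\cdot|_S$ is bounded for every generating set $S$. It has \emph{countable cofinality} if it is the union of a strictly increasing sequence of subgroups. It is \emph{strongly bounded} if all of its isometric actions have bounded orbits, and this holds exactly when it is Cayley bounded and does not have countable cofinality \cite{dC}.

Bergman proved that infinite symmetric groups are Cayley bounded \cite{B}. An earlier example, under the continuum hypothesis, is due to Shelah \cite{S}. Later examples include automorphism groups of doubly transitive chains \cite{DH}, infinite powers of finite perfect groups \cite{dC}, and the locally indicable groups which Corson obtained by iterating HNN extensions \cite{C}. All of these are uncountable. Bergman asked the following in \cite{B}.

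\begin{center}
\emph{Is there a countably infinite Cayley bounded group?}
\end{center}

An example could be neither finitely generated nor abelian. It would have countable cofinality, but Khelif showed that an uncountable Cayley bounded group can have countable cofinality \cite{K}. Nor does Cayley boundedness require cardinality continuum, since Corson and Shelah constructed strongly bounded groups of cardinality $\aleph_1$ in ZFC \cite{CS}. As far as we know the countable case has remained open. We show that the answer is negative.

\begin{bigtheorem}\label{groups}
Every countably infinite group has a generating set $S$ for which $|\cdot|_S$ is unbounded.
\end{bigtheorem}

Together with \cite{CS}, this shows that the least cardinality of an infinite Cayley bounded group is exactly $\aleph_1$.

The question makes sense for other structures (see \cite{K}, \cite{MMR}). By an \emph{algebra} we mean a set $A$ with finitely many finitary operations. For $X \subseteq A$ let $X^{[n]}$ be the set of values, at arguments from $X$, of terms with at most $n$ occurrences of variables and operation symbols. The subalgebra generated by $X$ is then $\langle X\rangle = \bigcup_n X^{[n]}$. We say that $A$ has the \emph{Bergman property} if each generating set $S$ satisfies $S^{[n]} = A$ for some $n$. For groups this is the same as Cayley boundedness.

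\begin{bigtheorem}\label{algebras}
A countably infinite algebra $A$ fails to have the Bergman property in each of the following cases:
\begin{enumerate}
\item there is a finite $F \subseteq A$ such that $A$ is not a union of finitely many proper subalgebras which include $F$;
\item $A$ is an associative ring;
\item $A$ is a division ring, with inversion among the operations (and $0^{-1} = 0$).
\end{enumerate}
\end{bigtheorem}

Some hypothesis is needed, since the only generating set of the semigroup $(\omega, \min)$ is $\omega$ itself. Our last result sharpens Khelif's example. Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\mathbb{Z}$.

\begin{bigtheorem}\label{cofinality}
Every nontrivial locally indicable group $K$ embeds in a simple, locally indicable, Cayley bounded group of countable cofinality and of cardinality $|K|^{\aleph_0}$.
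\end{bigtheorem}

The last of these theorems uses the device behind \cite[Theorem 3]{C}, which one might call compression. Corson adjoins letters in terms of which prescribed elements become short words, and he iterates this until no unbounded length function survives. For Theorem \ref{cofinality} we run his iteration while preserving a chain of subgroups.

For Theorems \ref{groups} and \ref{algebras} nothing may be adjoined, but a similar notion of compression appears. We show that a countable algebra with the Bergman property must already contain compressing letters, and that these can be found subject to constraints on their $m$-tuples. Replacing generators by their compressing letters lets us constrain $(m+1)$-tuples as well. Iterating, we obtain generators for which the words of any given length miss some element.

Section \ref{prelim} sets up the constraints, using ultrafilters. Theorems \ref{groups} and \ref{algebras} are proved in Section \ref{main}, and Theorem \ref{cofinality} in Section \ref{example}. Section \ref{concluding} contains a remark on the axiom of choice and two questions. We work in ZFC.

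\section{Ultrafilter Preliminaries}\label{prelim}

Fix a nonempty set $A$. We identify $m \in \omega$ with $\{0, \ldots, m-1\}$. The notation $X^m$ always means a Cartesian power, and $\ran(x)$ is the set of entries of a tuple $x$. For background on products and limits of ultrafilters see \cite{HS}.

A \emph{type} is an ultrafilter $p$ on $A^I$, where $I$ is a nonempty finite set. Given a nonempty finite set $M$ and any function $f: M \rightarrow I$, the \emph{face} $p_f$ is the ultrafilter on $A^M$ defined by
$$E \in p_f \Longleftrightarrow \{x \in A^I \mid x\circ f \in E\} \in p.$$
When $M = m$ we call $p_f$ an \emph{$m$-face}. A face of a face of $p$ is a face of $p$.

If $p$ and $q$ are types on $A^I$ and $A^J$, their \emph{product} is the type on $A^{I \sqcup J}$ defined by
$$E \in p \otimes q \Longleftrightarrow \{x \in A^I \mid \{y \in A^J \mid (x, y) \in E\} \in q\} \in p.$$
This operation is associative. Suppose that $p_j$ is a type on $A^{I_j}$ for $1 \leq j \leq n$ and that $f: M \rightarrow I_1 \sqcup \cdots \sqcup I_n$. Put $M_j = f^{-1}(I_j)$ and $f_j = f \upharpoonright M_j$. The definitions give the following equality of ultrafilters on $A^M$:
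\begin{equation}\label{faces}
(p_1 \otimes \cdots \otimes p_n)_f = \bigotimes_{j \,:\, M_j \neq \emptyset} (p_j)_{f_j}.
\end{equation}
Here the factors are taken in increasing order of $j$.

\begin{definitions}
Let $m \geq 1$ and let $\Pa$ be a nonempty finite set of ultrafilters on $A^m$. A type is \emph{subordinate} to $\Pa$ if all of its $m$-faces belong to $\Pa$. We call $\Pa$ a \emph{pattern of arity $m$} if
\begin{enumerate}
\item each member of $\Pa$ is subordinate to $\Pa$; and
\item the product of two types subordinate to $\Pa$ is subordinate to $\Pa$.
\end{enumerate}
A \emph{neighborhood} of $\Pa$ is a set $U \subseteq A^m$ which belongs to every member of $\Pa$. For $U \subseteq A^m$, a set $X \subseteq A$ is \emph{$U$-homogeneous} if $X^m \subseteq U$.
\end{definitions}

The neighborhoods of $\Pa$ form a filter. The empty set is $U$-homogeneous, and so is any subset of a $U$-homogeneous set. Faces of subordinate types are subordinate.

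\begin{lemma}\label{basic}
Let $m \geq 1$.
\begin{enumerate}
\item If $U \subseteq A^m$ belongs to every $m$-face of a type $p$, then the set of $x$ for which $\ran(x)$ is $U$-homogeneous belongs to $p$.
\item If $\Pa$ is a pattern of arity $m$, then an ultrafilter on $A^m$ which contains all neighborhoods of $\Pa$ is a member of $\Pa$.
\item For any type $q$, the set $\Pa_m(q)$ of all $m$-faces of the powers $q^{\otimes n}$, $n \geq 1$, is a pattern.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be a type on $A^I$. The set in question is the intersection of the finitely many sets $\{x \mid x \circ f \in U\}$ with $f: m \rightarrow I$.

(2) Suppose that the ultrafilter $r$ is not in $\Pa$. Choose $U_p \in p \setminus r$ for each $p \in \Pa$. Since $\Pa$ is finite, the neighborhood $\bigcup_{p \in \Pa} U_p$ is not in $r$.

(3) The right side of (\ref{faces}) has at most $|M|$ factors. So every member of $\Pa_m(q)$ is an $m$-face of some $q^{\otimes n}$ with $n \leq m$, and $\Pa_m(q)$ is finite. Its members are subordinate to it because faces of faces are faces.

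Let $p$ and $p'$ be subordinate to $\Pa_m(q)$. A face of $p$ or $p'$ on at most $m$ coordinates is a face of one of its $m$-faces, and hence is a face of a power of $q$. By (\ref{faces}), an $m$-face of $p \otimes p'$ is therefore either a face of a power of $q$, or the product of a face of some $q^{\otimes n}$ with a face of some $q^{\otimes n'}$. In the second case it is a face of $q^{\otimes (n + n')}$, by (\ref{faces}) again.
\end{proof}

The next lemma allows us to build homogeneous sets one finite piece at a time. It is a version of the inductive step in the usual ultrafilter proof of Ramsey's theorem.

\begin{lemma}\label{extension}
For each neighborhood $U$ of a pattern $\Pa$ there is a neighborhood $U^*$ of $\Pa$ with the following property. If $X$ is finite and $U^*$-homogeneous, then there is a neighborhood $V$ of $\Pa$ such that $X \cup Y$ is $U$-homogeneous for every $V$-homogeneous $Y$.
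\end{lemma}

\begin{proof}
Let $m$ be the arity of $\Pa$. For $x \in A^m$ put
$$E_x = \{y \in A^m \mid \ran(x) \cup \ran(y) \text{ is $U$-homogeneous}\}.$$
If $p, q \in \Pa$ then $p \otimes q$ is subordinate to $\Pa$, so Lemma \ref{basic}(1) gives $\{x \mid E_x \in q\} \in p$. Hence
$$U^* = U \cap \bigcap_{q \in \Pa} \{x \in A^m \mid E_x \in q\}$$
is a neighborhood of $\Pa$. If $X$ is finite and $U^*$-homogeneous then $V = U \cap \bigcap_{x \in X^m} E_x$ is also a neighborhood.

Let $Y$ be $V$-homogeneous. If $X$ or $Y$ is empty then $X \cup Y$ is $U$-homogeneous because $U^*, V \subseteq U$. Otherwise, any $m$-tuple from $X \cup Y$ has its entries in $\ran(x) \cup \ran(y)$ for some $x \in X^m$ and $y \in Y^m$. As $y \in E_x$, the tuple lies in $U$.
\end{proof}

\section{Theorems \ref{groups} and \ref{algebras}}\label{main}

Throughout this section $A$ is a countably infinite algebra. Notice that an element of $(T \cup X)^{[k]}$ always lies in $(T \cup Y)^{[k]}$ for some $Y \subseteq X$ with $|Y| \leq k$.

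\begin{definitions}
Let $T \subseteq A$ be finite, let $\Pa$ be a pattern, and let $k \geq 1$.

The pair $(T, \Pa)$ is \emph{generating} if for every finite $B \subseteq A$ and every neighborhood $U$ of $\Pa$ there is a finite $U$-homogeneous $X$ with $B \subseteq \langle T \cup X\rangle$.

The pair $(T, \Pa)$ is \emph{$k$-compressing} if for every $a \in A$ and every neighborhood $U$ of $\Pa$ there is a $U$-homogeneous $X$ with $a \in (T \cup X)^{[k]}$.
\end{definitions}

\subsection{Theorem \ref{algebras} (1)}

We need three lemmas. The first says that compression requires terms longer than the arity of the pattern.

\begin{lemma}\label{short}
If $\Pa$ is a pattern of arity $m$ and $T \subseteq A$ is finite, then $(T, \Pa)$ is not $m$-compressing.
\end{lemma}

\begin{proof}
For $x \in A^m$ let $C(x) = (T \cup \ran(x))^{[m]}$. There are finitely many operations, so some $N \in \omega$ bounds $|C(x)|$ for all $x$. For a given $p \in \Pa$, at most $N$ elements $a$ satisfy $\{x \mid a \in C(x)\} \in p$, since any $N+1$ members of $p$ have a common point. As $\Pa$ is finite and $A$ is infinite, there is some $b \in A$ for which
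$$U = \{x \in A^m \mid b \notin C(x)\}$$
is a neighborhood of $\Pa$. In particular $U \neq \emptyset$, so $b \notin T^{[m]}$. If $b \in (T \cup X)^{[m]}$, then $X$ is nonempty and $b \in C(x)$ for some $x \in X^m$. Thus $X$ is not $U$-homogeneous.
\end{proof}

The second lemma turns failure of compression into an unbounded generating set.

\begin{lemma}\label{diagonal}
Let $\{(F_n, \Pa_n)\}_{n \geq 1}$ be generating pairs whose patterns have arities $m_1 \leq m_2 \leq \cdots$. Suppose that for each $n$
\begin{enumerate}
\item every member of $\Pa_{n+1}$ is subordinate to $\Pa_n$; and
\item there is no finite $T$ for which $(T, \Pa_n)$ is $n$-compressing.
\end{enumerate}
Then $A$ does not have the Bergman property.
\end{lemma}

\begin{proof}
Enumerate $A = \{a_n\}_{n \geq 1}$. We construct finite sets $T_1 \subseteq T_2 \subseteq \cdots$, neighborhoods $U_n$ of $\Pa_n$, and elements $b_n$ such that
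\begin{enumerate}
\item[(a)] $F_n \cup \{a_i \mid 1 \leq i < n\} \subseteq \langle T_n\rangle$;
\item[(b)] $b_i \notin (T_n \cup Y)^{[i]}$ whenever $1 \leq i < n$ and $Y$ is $U_n$-homogeneous.
\end{enumerate}
Begin with $T_1 = F_1$ and $U_1 = A^{m_1}$.

Suppose that $T_n$, $U_n$ and the $b_i$ with $i < n$ are given. By (2) there are $b_n \in A$ and a neighborhood $W$ of $\Pa_n$ such that $b_n \notin (T_n \cup Y)^{[n]}$ for all $W$-homogeneous $Y$. Let $U = U_n \cap W$, and take $U^*$ from Lemma \ref{extension}. Since $(F_n, \Pa_n)$ is generating, there is a finite $U^*$-homogeneous $X$ with
$$F_{n+1} \cup \{a_n\} \subseteq \langle F_n \cup X\rangle.$$
Then $T_{n+1} = T_n \cup X$ satisfies (a).

Let $V$ be the neighborhood of $\Pa_n$ which Lemma \ref{extension} provides for $X$, and put
$$U_{n+1} = \{y \in A^{m_{n+1}} \mid y \upharpoonright m_n \in V\}.$$
By (1) this is a neighborhood of $\Pa_{n+1}$. Let $Y$ be $U_{n+1}$-homogeneous. An $m_n$-tuple from $Y$ extends to an $m_{n+1}$-tuple from $Y$ by repeating an entry, so $Y$ is $V$-homogeneous. Therefore $X \cup Y$ is both $U_n$-homogeneous and $W$-homogeneous. This gives $b_i \notin (T_n \cup X \cup Y)^{[i]}$ for $1 \leq i \leq n$, which is (b) for $n+1$.

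By (a), the set $S = \bigcup_n T_n$ generates $A$. Taking $Y = \emptyset$ in (b) shows that $b_i \notin T_n^{[i]}$ for all $n > i$. Hence $b_i \notin S^{[i]}$ for every $i \geq 1$.
\end{proof}

The third lemma is the main step. It uses compression to raise the arity.

\begin{lemma}\label{stepup}
Let $F \subseteq A$ be finite, and let $u$ be an ultrafilter on $A$ such that $\langle F \cup D\rangle = A$ for all $D \in u$. Suppose that $(T, \Pa)$ is $k$-compressing, where $\Pa$ has arity $m$. Then there is a pattern $\Pa'$ of arity $m+1$, all of whose members are subordinate to $\Pa$, such that $(F \cup T, \Pa')$ is generating.
\end{lemma}

\begin{proof}
For $a \in A$ and a neighborhood $U$ of $\Pa$ let
$$E(a, U) = \{x \in A^k \mid \ran(x) \text{ is $U$-homogeneous and } a \in (T \cup \ran(x))^{[k]}\}.$$
This set is nonempty. Indeed, compression gives a $U$-homogeneous $X$ with $|X| \leq k$ and $a \in (T \cup X)^{[k]}$. If $X$ is empty we may replace it by a $U$-homogeneous singleton, which exists by Lemma \ref{basic}(1) applied to a member of $\Pa$. We then list $X$ as a $k$-tuple, with repetitions if necessary.

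Since $E(a, U \cap U') \subseteq E(a, U) \cap E(a, U')$, for each $a$ we can choose an ultrafilter $p_a$ on $A^k$ which contains all of the sets $E(a, U)$. Every $m$-face of $p_a$ contains all neighborhoods of $\Pa$. So $p_a$ is subordinate to $\Pa$ by Lemma \ref{basic}(2). We also have
\begin{equation}\label{decode}
\{x \in A^k \mid a \in \langle T \cup \ran(x)\rangle\} \in p_a.
\end{equation}

Let $q$ be the limit of the $p_a$ along $u$, that is,
$$E \in q \Longleftrightarrow \{a \in A \mid E \in p_a\} \in u.$$
For each $f: m \rightarrow k$ the function $a \mapsto (p_a)_f$ takes its values in the finite set $\Pa$. It is therefore constant on a member of $u$, and by the definition of $q$ this constant value is $q_f$. There are finitely many such $f$, so
$$D_0 = \{a \in A \mid (p_a)_f = q_f \text{ for all } f: m \rightarrow k\} \in u.$$
Passing to faces, we obtain
\begin{equation}\label{agree}
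(p_a)_f = q_f \quad \text{whenever } a \in D_0,\ f: M \rightarrow k \text{ and } 1 \leq |M| \leq m.
\end{equation}
In particular $q$ is subordinate to $\Pa$, and so are its powers and their faces. Thus every member of the pattern $\Pa' = \Pa_{m+1}(q)$ is subordinate to $\Pa$.

To see that $(F \cup T, \Pa')$ is generating, let $U'$ be a neighborhood of $\Pa'$ and let $B \subseteq A$ be finite. The set $U'$ belongs to each of the finitely many $(m+1)$-faces of $q$. Hence
$$D = \{a \in D_0 \mid U' \text{ belongs to every $(m+1)$-face of } p_a\} \in u.$$
As $F \cup D$ generates $A$, there are $d_1, \ldots, d_n \in D$, with $n \geq 1$, such that $B \subseteq \langle F \cup \{d_1, \ldots, d_n\}\rangle$. Let
$$p = p_{d_1} \otimes \cdots \otimes p_{d_n}.$$
The coordinates of $p$ form $n$ blocks of size $k$.

We claim that $U'$ belongs to every $(m+1)$-face $p_f$. If the image of $f$ lies in a single block, say the $j$th, then $p_f$ is an $(m+1)$-face of $p_{d_j}$, and it contains $U'$ because $d_j \in D$. Otherwise the preimage under $f$ of each block has at most $m$ elements. Then (\ref{faces}) and (\ref{agree}) give $p_f = (q^{\otimes n})_f \in \Pa'$, and again $U' \in p_f$.

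By the claim and Lemma \ref{basic}(1), $p$ contains the set of $(x_1, \ldots, x_n) \in (A^k)^n$ for which $X = \bigcup_j \ran(x_j)$ is $U'$-homogeneous. By (\ref{decode}), for each $j$ it also contains the set of tuples for which $d_j \in \langle T \cup \ran(x_j)\rangle$. A tuple in the intersection of these finitely many sets gives a finite $U'$-homogeneous $X$ with $B \subseteq \langle F \cup T \cup X\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebras} (1)]
By hypothesis, the complements of the proper subalgebras which include $F$ have the finite intersection property. Let $u$ be an ultrafilter on $A$ containing all of these complements. If $D \in u$ then $\langle F \cup D\rangle \in u$, so $\langle F \cup D \rangle = A$. Thus $(F_1, \Pa_1)$ is a generating pair, where $F_1 = F$ and $\Pa_1 = \Pa_1(u) = \{u\}$.

Suppose for contradiction that $A$ has the Bergman property. Assume that we have a generating pair $(F_m, \Pa_m)$ with $\Pa_m$ of arity $m$. The constant sequence with value $(F_m, \Pa_m)$ satisfies hypothesis (1) of Lemma \ref{diagonal}, so it must violate hypothesis (2). That is, $(T, \Pa_m)$ is $k$-compressing for some finite $T$ and some $k$. Lemma \ref{stepup} now gives a generating pair $(F_{m+1}, \Pa_{m+1})$ in which $\Pa_{m+1}$ has arity $m+1$ and its members are subordinate to $\Pa_m$.

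The resulting sequence $\{(F_m, \Pa_m)\}_{m \geq 1}$ satisfies hypothesis (1) of Lemma \ref{diagonal} by construction, and it satisfies hypothesis (2) by Lemma \ref{short}. So $A$ does not have the Bergman property, a contradiction.
\end{proof}

\subsection{Theorem \ref{groups}}

We use the covering lemma of B. H. Neumann \cite{N}: if a group is the union of finitely many subgroups, then one of them has finite index. Let $G$ be a countably infinite group.

\medskip

\noindent \textbf{Case 1.} Suppose that $G$ has no infinite strictly descending chain of normal subgroups of finite index. Then it has a least normal subgroup $N$ of finite index, and every subgroup of finite index includes $N$. Let $F$ be a transversal for $N$ in $G$. The only subgroup of finite index which includes $F$ is $G$. By Neumann's lemma, $G$ is not a finite union of proper subgroups which include $F$. Theorem \ref{algebras} (1) now gives the required generating set.

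\medskip

\noindent \textbf{Case 2.} Suppose that $G = N_0 > N_1 > \cdots$ is a strictly descending chain of normal subgroups of finite index. We use generators converging to the identity, a familiar device for profinite groups (see \cite{RZ}).

Let $R_j$ be a transversal for $N_{j+1}$ in $N_j$, and enumerate $G = \{g_j\}_{j \in \omega}$. For each $j$ write $g_j = r_0 \cdots r_{j-1}h_j$ with $r_i \in R_i$ and $h_j \in N_j$. The set
$$S = \{1\} \cup \bigcup_{j \in \omega} (R_j \cup \{h_j\})$$
generates $G$, and $S \setminus N_j$ is finite for every $j$.

Let $\pi: G \rightarrow \widehat{G} = \varprojlim G/N_j$ be the natural map, which has dense image. The group $\widehat{G}$ is infinite, compact and Hausdorff, so it is uncountable. The set $\pi(S)$ contains the identity and has only finitely many points outside each neighborhood of the identity, so it is compact. Each $\pi(S^{[n]})$ is a finite union of continuous images of finite powers of $\pi(S)$, and is therefore compact too. If $S^{[n]} = G$ for some $n$, then $\pi(G)$ is closed and dense, so $\pi(G) = \widehat{G}$. This is impossible because $G$ is countable. Thus $|\cdot|_S$ is unbounded. \qed

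\subsection{Theorem \ref{algebras} (2) and (3)}

Let $A$ be a countably infinite associative ring. Suppose first that it has an infinite strictly descending chain $A = N_0 > N_1 > \cdots$ of two-sided ideals of finite additive index. Form $S$ as in Case 2 for the additive group. The ring operations are continuous on $\varprojlim A/N_j$, so each $S^{[n]}$ has compact image there. As before, $S^{[n]} \neq A$ for all $n$.

If there is no such chain, then $A$ has a least two-sided ideal $N$ of finite index. Let $F$ be a transversal for $N$. By a lemma of Lewin \cite{L}, a subring of finite index in an associative ring includes a two-sided ideal of finite index. So the only subring of finite index which includes $F$ is $A$. Neumann's lemma for the additive group shows that part (1) applies.

Finally let $A$ be a countably infinite division ring. A division subring $E$ of finite additive index is infinite, and $A/E$ is a finite vector space over $E$, so $E = A$. By Neumann's lemma, part (1) applies with $F = \emptyset$. \qed

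\section{Theorem \ref{cofinality}}\label{example}

Local indicability passes to free products and to unions of chains, and it implies torsion-freeness. We need two further facts. The first is due to Karrass and Solitar \cite{KS} (see \cite[Proposition 4.1]{C} for this form). The second is Corson's compression step \cite[Construction 4.3 and the proof of Lemma 4.4]{C}.

\begin{proposition}\label{cited}
Let $J$ be a locally indicable group.
\begin{enumerate}
\item An HNN extension of $J$ with any number of stable letters and with cyclic associated subgroups is locally indicable.
\item Let $\sigma: \mathbb{Z} \rightarrow J \setminus \{1\}$. In the HNN extension
$$L = \langle J, \{t_z\}_{z \in \mathbb{Z}} \mid t_z\sigma(z)t_z^{-1} = \sigma(z+1) \text{ for } z \in \mathbb{Z}\rangle$$
the $t_z$ freely generate a free subgroup, and the further HNN extension $\langle L, t \mid tt_zt^{-1} = t_{z+1} \text{ for } z \in \mathbb{Z}\rangle$ is locally indicable.
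\end{enumerate}
\end{proposition}

A \emph{filtered group} is a group $J$ together with subgroups $J_0 \leq J_1 \leq \cdots$ whose union is $J$. The \emph{level} $\ell(g)$ of $g \in J$ is the least $n$ with $g \in J_n$. An \emph{enlargement} of $J$ is a filtered group $J' \geq J$ such that $J'_n \cap J = J_n$ for all $n$. Enlargements preserve levels. The union of a chain of enlargements, filtered by the unions of the corresponding subgroups, enlarges each member of the chain.

\begin{lemma}\label{tasks}
Let $J$ be a locally indicable filtered group. Each of the following tasks can be carried out in a locally indicable enlargement $J'$ which is generated by $J$ and countably many further elements.
\begin{enumerate}
\item Given $g, h \in J \setminus \{1\}$, make $g$ and $h$ conjugate.
\item Given $\sigma: \mathbb{Z} \rightarrow J_0 \setminus \{1\}$, provide elements $t$ and $\{t_z\}_{z \in \mathbb{Z}}$ with $t_z\sigma(z)t_z^{-1} = \sigma(z+1)$ and $tt_zt^{-1} = t_{z+1}$ for all $z$.
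\item Given $g, h \in J$ with $\ell(g) = \ell(h)$, arrange that $h \in J'_0\, g\, J'_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $J'$ is an HNN extension of $J$ whose associated subgroups all lie in $J_n$. For $j < n$ put $J'_j = J_j$. For $j \geq n$ let $J'_j$ be generated by $J_j$ and the stable letters. When $j \geq n$, reducing a word whose coefficients lie in $J_j$ keeps the coefficients in $J_j$. So $J'_j \cap J = J_j$ by Britton's lemma \cite[Chapter IV]{LS}, and $J'$ is an enlargement.

For (1) we use this observation with $n = \max(\ell(g), \ell(h))$ and the infinite cyclic groups $\langle g \rangle$ and $\langle h \rangle$. For (2) we use it twice with $n = 0$. In both cases Proposition \ref{cited} gives local indicability.

For (3) let $J' = J * \langle a\rangle$ with $\langle a \rangle$ infinite cyclic. Put $b = h^{-1}ag$ and $J'_j = \langle J_j, a, b\rangle$ for all $j$. Then $h = agb^{-1} \in J'_0\, g\, J'_0$. We must check that $J'_j \cap J = J_j$. If $j \geq \ell(g)$ then $J'_j = J_j * \langle a\rangle$, and this is clear.

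Suppose that $j < \ell(g)$, so that $g, h \notin J_j$. An element of $J'_j \setminus J_j$ can be written as $x_0c_1x_1 \cdots c_rx_r$, where $r \geq 1$, $x_i \in J_j$, $c_i \in \{a^{\pm 1}, b^{\pm 1}\}$, and $x_i \neq 1$ whenever $c_{i+1} = c_i^{-1}$. Substitute $h^{-1}ag$ for $b$. In the resulting word, a coefficient between consecutive occurrences of $a^{\pm 1}$ with opposite exponents is either a conjugate of some $x_i \neq 1$, or one of
$$x_ig^{-1}, \quad gx_i, \quad x_ih^{-1}, \quad hx_i.$$
All of these are nontrivial. So no occurrence of $a^{\pm 1}$ cancels, and the element is not in $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cofinality}]
Let $\kappa = |K|^{\aleph_0}$, so that $\kappa^{\aleph_0} = \kappa \geq \aleph_1$. Let $K'$ be the free product of $K$ with a free group of rank $\kappa$. Let $G^0$ be the free product of $K'$ with the free group on $y_1, y_2, \ldots$, filtered by the subgroups $\langle K', y_1, \ldots, y_n\rangle$ for $n \in \omega$.

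We define a chain $\{G^{\alpha}\}_{\alpha < \omega_1}$ of locally indicable enlargements of cardinality $\kappa$, taking unions at limit stages. Given $G^{\alpha}$, there are $\kappa$ tasks as in Lemma \ref{tasks} whose data lie in $G^{\alpha}$. We well-order them in type $\kappa$ and carry them out one after another, again taking unions at limits. The result is $G^{\alpha + 1}$.

Let $G = \bigcup_{\alpha < \omega_1} G^{\alpha}$, with its filtration $\{G_n\}_{n \in \omega}$. This group is locally indicable, includes $K$, and has cardinality $\kappa$. It has countable cofinality because $y_{n+1} \in G_{n+1} \setminus G_n$. Every countable subset of $G$ lies in some $G^{\alpha}$, so every task with data in $G$ has been carried out in $G$. In particular all nontrivial elements are conjugate, and $G$ is simple.

Let $S$ generate $G$. We first show, as in \cite{C}, that $|\cdot|_S$ is bounded on $G_0$. If it is not, choose $\sigma(n) \in G_0$ with $|\sigma(n)|_S > n^3$ for $n \geq 0$, and put $\sigma(z) = \sigma(0)$ for $z < 0$. Take $t$ and the $t_z$ from task (2), and let $M$ bound the lengths of $\sigma(0)$, $t_0$ and $t$. For $j \geq 0$ we have $t_j = t^jt_0t^{-j}$, so $|t_j|_S \leq (2j+1)M$. Since $\sigma(n)$ is the conjugate of $\sigma(0)$ by $t_{n-1} \cdots t_0$, we get
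$$n^3 < |\sigma(n)|_S \leq (2n^2 + 1)M$$
for all $n \geq 1$, which is false for large $n$.

So let $P$ bound $|\cdot|_S$ on $G_0$, and let $h \in G$. The subgroup $G_{\ell(h)}$ is proper, so some $s \in S$ has $\ell(s) > \ell(h)$. Then $\ell(hs) = \ell(s)$, and task (3) gives $hs \in G_0\, s\, G_0$. Hence $|h|_S \leq 2P + 2$, and $G$ is Cayley bounded.
\end{proof}

\section{Concluding Remarks}\label{concluding}

Although its proof uses many ultrafilters, Theorem \ref{groups} is a theorem of ZF. A countably infinite group is coded by a multiplication table $\mu$ on $\omega$, and we may apply the theorem in $L[\mu]$, where the axiom of choice holds. The assertion that a given $S \subseteq \omega$ generates the group and has unbounded word length is arithmetical in $\mu$ and $S$. It therefore remains true in the universe.

A group of cardinality $\aleph_{\omega}$ has countable cofinality, so it is never strongly bounded. The proof of Theorem \ref{groups} does not apply to it, because Lemma \ref{diagonal} exhausts the group in finite steps. Theorem \ref{cofinality} does not produce such a group either, because $|K|^{\aleph_0}$ is a cardinal of uncountable cofinality.

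\begin{question}
Is there a Cayley bounded group of cardinality $\aleph_{\omega}$?
\end{question}

Under the continuum hypothesis, Theorem \ref{cofinality} with $K = \mathbb{Z}$ gives a group of cardinality $\aleph_1$. In view of \cite{CS}, one may ask whether this assumption is needed.

\begin{question}
Does ZFC prove that there is a locally indicable Cayley bounded group of countable cofinality and of cardinality $\aleph_1$?
\end{question}

\end{document}
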